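\documentclass[10pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\cpl}{cpl}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
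\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Definite Hermitian lattices and pullbacks of polarizations]{Representations of definite Hermitian lattices and pullbacks of polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local-global principle for representations of positive definite Hermitian lattices over any order in a division algebra with positive involution. A locally represented lattice of large minimum is represented globally as soon as the ranks differ by at least $4$, $3$, $1$ or $2$, according as the algebra has Albert type I, II, III or IV. No primitivity is assumed, congruence conditions may be imposed, and none of the four numbers can be lowered. Earlier results of this kind required the larger rank to be at least twice the smaller. As a consequence, we obtain a local-global principle for pulling back polarizations of abelian varieties.
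\end{abstract}
\maketitle

\section{Introduction}

Hsia, Kitaoka and Kneser proved in \cite{HKK} that a positive definite quadratic lattice of rank $m \geq 2n+3$ represents every lattice of rank $n$ that it represents locally, provided the minimum of the latter is large enough. Kitaoka \cite{Ki2} asked whether $2n+3$ is the best bound. For \emph{primitive} local representations, the work of Ellenberg and Venkatesh \cite{EV} and of Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} shows that $m \geq n+3$ suffices. Without primitivity, the statement is false for $m = n+3$ \cite{Ki1}. The best positive results over $\Z$ come from combining \cite{EV, ELMW} with Kitaoka's papers \cite{Ki2, Ki3}, as was first done by Schulze-Pillot \cite{SP}. They require $m \geq 6$ for $n=2$, $m \geq 2n+1$ for $3 \leq n \leq 5$, and $m \geq 2n$ for $n \geq 6$. The correct range is left as an open question in \cite[\S 1.2]{ELMW}, the first unknown case being $n = 4$, $m=8$. Hermitian lattices over CM fields were treated by Hsia and Prieto-Cox \cite{HP}, again with $m > 2n$.

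Here we answer this question in the setting of Hermitian forms over an arbitrary division algebra with positive involution. This covers quadratic forms over totally real fields, Hermitian forms over CM fields, and both kinds of forms over quaternion algebras. It is also the generality in which the question arises for abelian varieties.

To state the result, let $D$ be a finite-dimensional division algebra over $\Q$ with a positive involution $a \mapsto a^*$. Let $E$ be its centre, let $F \subset E$ be the totally real subfield fixed by the involution, and write $\dim_E D = d^2$. Following Albert's classification \cite[\S 21]{Mum}, we put
\[
c(D) \ := \ \begin{cases}
4, & \text{if } D = F \text{ (type I)}, \\
3, & \text{if $D$ is a totally indefinite quaternion algebra over $F$ (type II)}, \\
1, & \text{if $D$ is a totally definite quaternion algebra over $F$ (type III)}, \\
2, & \text{if $E$ is a CM field (type IV) and } d \leq 2, \\
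1, & \text{if $E$ is a CM field (type IV) and } d \geq 3.
\end{cases}
\]
A \emph{Hermitian form} on a right $D$-vector space $V$ is a biadditive map $h \colon V \times V \to D$ with $h(va, wb) = a^* h(v,w) b$ and $h(w,v) = h(v,w)^*$. It is \emph{positive definite} if the rational quadratic form $\Tr_{D/\Q} h(v,v)$ is.

Fix a positive definite Hermitian space $(V,h)$ of dimension $m$, a right $D$-vector space $W$ of dimension $n \geq 1$, and a $\Z$-lattice $N \subset W$. For a positive definite Hermitian form $T$ on $W$, set
\[ \min(T) \ := \ \min_{0 \neq w \in N} \ \Tr_{D/\Q} T(w,w), \]
and let $X_T$ be the $\Q$-variety of $D$-linear maps $x \colon W \to V$ such that $h(xv, xw) = T(v,w)$ for all $v,w$.

\begin{maintheorem*}
Suppose $m - n \geq c(D)$, and let $\Omega$ be a compact open subset of $\Hom_D(W,V) \otimes_{\Q} \A_f$. There is a constant $C$ such that, for every positive definite $T$ with $\min(T) \geq C$,
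\[ X_T(\A_f) \cap \Omega \ \neq \ \emptyset \qquad \Longrightarrow \qquad X_T(\Q) \cap \Omega \ \neq \ \emptyset. \]
\end{maintheorem*}

Taking for $\Omega$ the set of maps that carry one lattice into another gives the local-global principle for lattices over any order of $D$, see Corollary \ref{LatticeCor}. In particular, $2n+3$ may be replaced by $n+4$ over every totally real field. Over a maximal order in a definite quaternion algebra, every integral positive definite Hermitian form in $n$ variables with large minimum is a sum of $n+1$ norms of linear forms, see Corollary \ref{QuatCor}. For abelian varieties, the theorem reduces to local conditions the question of which sufficiently ample polarizations are pulled back from a given one, see Corollary \ref{PolCor}.

The bound $c(D)$ is optimal for every $D$ of type I or II and for every CM field, in every rank $n$. It is also optimal for every $D$ of type III that ramifies at a finite prime, in every rank $n \geq 2$; see Proposition \ref{SharpProp}. The only case of positive codimension that we leave undecided is $m - n = 1$ for algebras of type IV with $d=2$. Our proof uses compactness, and gives no explicit value of $C$.

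The plan goes back to Kitaoka \cite{Ki2, Ki3}. A local solution $x$ represents primitively a lattice $N_x \supset N$, its \emph{saturation}, and one looks for an $x$ such that $N_x$ still has large minimum. The difficulty is that a change of $x$ that removes one short vector from $N_x$ may create others.

In \S 2 we deal with large primes. The point is that an integral lattice has only boundedly many short vectors, so that the kernel of a random linear form avoids them all. When the orthogonal complement of the image of $x$ is anisotropic, this has to be supplemented by a count of neighbouring maximal lattices.

In \S 3 we deal with the remaining primes, where the algebra may ramify and the congruence conditions are imposed. We move $x$ in a polynomial family along which the span of the short vectors acquires large covolume, and apply the non-divergence method of Kleinbock and Margulis \cite{KM, KT} to an exterior power. This produces a saturation of large minimum, see Theorem \ref{SatThm}.

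In \S 4 we pass to global solutions by the method of \cite{EV}, using the equidistribution theorem of \cite{ELMW}. For Hermitian forms over a CM field in codimension two there is an additional obstacle: the relevant adelic orbit can lie in an orbit of a symplectic group even though $N_x$ has no short vector. We get past it by multiplying $x$ by id\`eles of norm one. The section ends with the applications and the counterexamples.

\subsection*{Notation}
We write $\Tr = \Tr_{D/\Q}$, $k = m-n$ and $\rho = \dim_{\Q} W$. Until \S\ref{AppSec} we assume $k \geq c(D)$. The letter $\pp$ denotes a finite prime of $F$, a subscript $\pp$ denotes completion, and $\widehat M = M \otimes_{\Z} \widehat{\Z}$. An \emph{isometry} is a linear map that preserves the forms; it need not be surjective. A form $T$ gives $W$ the Euclidean structure $\la v, w \ra = \Tr T(v,w)$, with length $|w|$. Covolumes and successive minima $\lambda_1 \leq \lambda_2 \leq \cdots$ refer to this structure. Constants and bounds may depend on $D, V, h, N$ and $\Omega$, but never on $T$ or on a point of $X_T$.

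\section{Saturations and their short vectors at large primes}

Fix a maximal order $\OO \subset D$ and an $\OO$-lattice $M \subset V$. Changing $N$ alters $\min(T)$ by a bounded factor, so we may take $N$ to be an $\OO$-lattice. The set $\Omega$ is a finite union of cosets of a multiple of $\Hom_{\OO}(N,M) \otimes \widehat\Z$, and it suffices to treat one coset. We may then enlarge $M$, and multiply $h$ and every $T$ by one positive integer. We therefore assume that
\begin{equation} \label{SetupEqn}
\Omega = \prod_{\pp} \Omega_{\pp}, \qquad \Omega_{\pp} \subset \Hom_{\OO_{\pp}}(N_{\pp}, M_{\pp}), \qquad h(M,M) \subset \OO,
\end{equation}
where each $\Omega_{\pp}$ is a coset of a lattice, and the middle inclusion is an equality for almost all $\pp$.

\begin{definition}
Put $\Omega_T := X_T(\A_f) \cap \Omega$. The \emph{saturation} of $x \in \Omega_T$ is the $\OO$-lattice
\[ N_x \ := \ \{ w \in W \ | \ x(w) \in \widehat M \}. \]
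\end{definition}

By \eqref{SetupEqn}, $N_x$ contains $N$, and $T(N_x, N_x) \subset \OO$. Thus $N_x$ is an integral Euclidean lattice. In particular, only finitely many saturations occur for a given $T$.

We use the following facts from the geometry of numbers. In an integral Euclidean lattice of rank $r$, every sublattice has covolume at least $1$, and at most $(2R+1)^r$ vectors have length $\leq R$. Every Euclidean lattice has a \emph{reduced basis} $b_1, \dots, b_r$, for which
\begin{equation} \label{RedEqn}
\Big| \sum c_j b_j \Big| \ \asymp \ \max_j \, |c_j| \, \lambda_j \qquad (c_j \in \R),
\end{equation}
with constants depending only on $r$.

\begin{lemma} \label{BoundLemma}
For $a \in D$, the operator norm of $w \mapsto wa$ is bounded independently of $T$. If $|v|$ and $|w|$ are bounded, then so is $T(v,w) \in D \otimes \R$.
\end{lemma}
\begin{proof}
The adjoint of multiplication by $a$ is multiplication by $a^*$. Hence the square of the operator norm is a root of the minimal polynomial of $aa^*$. The second claim follows from $\Tr(T(v,w)a) = \la v, wa \ra$.
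\end{proof}

\begin{lemma} \label{CountLemma}
Let $L_1 \subset L_2$ be Euclidean lattices of rank $\rho$ with $\la L_1, L_2 \ra \subset \Z$, and let $I = [L_2 : L_1]$. For $R \geq 1$, the number of $w \in L_2$ with $|w| \leq R$ and $|w|^2 \in \Z$ is $O_{\rho, R}\big(I^{\frac12 - \frac{1}{2\rho}}\big)$.
\end{lemma}
\begin{proof}
Let $L \subset L_2$ be a sublattice of any rank. It pairs integrally with $L \cap L_1$, which has index at most $I$ in $L$. So $1 \leq \covol(L) \covol(L \cap L_1) \leq I \covol(L)^2$.

Take a reduced basis of $L_2$, and let $s$ be the number of successive minima that are less than $1$. If $s=0$, there are $O(1)$ vectors of length $\leq R$. Otherwise the inequality above gives $\prod_{j \leq s} \lambda_j^{-1} \ll I^{1/2}$. By \eqref{RedEqn}, the coordinates $c_2, \dots, c_\rho$ of a vector $w$ with $|w| \leq R$ can be chosen in
\[ \ll \ \prod_{2 \leq j \leq s} \lambda_j^{-1} \ \leq \ \Big( \prod_{j \leq s} \lambda_j^{-1} \Big)^{1 - 1/\rho} \ \ll \ I^{\frac12 - \frac1{2\rho}} \]
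ways. Given these and the integer $|w|^2$, there are at most two values of $c_1$.
\end{proof}

Next we recall the local theory, for which see \cite[Ch.\ I, \S 9]{Knus} and \cite[Ch.\ 10]{Sch}. Suppose $E_{\pp}$ is a field. Then $D_{\pp}$ is a matrix algebra over a division algebra $\Delta$. Morita equivalence replaces a Hermitian space $V_{\pp}$ over $D_{\pp}$ by an $\epsilon$-Hermitian space $V^{\flat}$ over $\Delta$, where $\epsilon = \pm 1$; as a module, $V_{\pp}$ is functorially a sum of copies of $V^{\flat}$. We keep the letters $h$ and $T$ for the resulting forms. The possibilities are as follows, where $u$ is the largest dimension of an anisotropic space and $\kappa = \dim V^{\flat} - \dim W^{\flat}$.
\begin{center}
\begin{tabular}{l|l|l|c|c}
type & $\Delta$ & form & $u$ & $\kappa$ \\ \hline
I, or II with $D_\pp$ split & $F_\pp$ & symmetric & $4$ & $kd$ \\
II with $D_\pp$ ramified & quaternions & skew-Hermitian & $3$ & $k$ \\
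III with $D_\pp$ split & $F_\pp$ & alternating & $0$ & $2k$ \\
III with $D_\pp$ ramified & quaternions & Hermitian & $1$ & $k$ \\
IV & $E_\pp$ & Hermitian & $2$ & $kd$
\end{tabular}
\end{center}
The hypothesis $k \geq c(D)$ gives $\kappa \geq u$ in each row, and $\kappa = 1$ can occur only in the fourth.

\subsection{Removing short vectors}

For the rest of this section we discard a finite set of primes. We may then assume that $\pp$ is odd and unramified in $E$, that $\Omega_\pp = \Hom_{\OO_\pp}(N_\pp, M_\pp)$, and that $M_\pp$ is self-dual. We may also assume that $\OO_\pp \simeq \mathrm{M}_d(\oo)$, where $\oo$ is the ring of integers of $E_\pp$, and that the involution is adjoint to a unimodular form on $\oo^d$. Here $\pp$ is allowed to split in $E$. Morita equivalence now applies to lattices as well, and is compatible with duals. Let $\varpi$ be a uniformizer of $F_\pp$, and $q$ the size of its residue field.

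We write $\Lambda^{\sharp}$ for the dual of an $\oo$-lattice $\Lambda$. We call $\Lambda$ \emph{integral} if $\Lambda \subset \Lambda^{\sharp}$, and \emph{maximal} if it is maximal among integral lattices. All maximal lattices in a given space are isometric, see \cite[91:2]{OM} and \cite{Shi}. The lattice $M^{\flat}$ is maximal.

\begin{theorem} \label{LargeThm}
For each $R \geq 1$ there is a constant $q_0$ with the following property. If $q > q_0$ and $x \in \Omega_T$, then there is an $x' \in \Omega_T$, equal to $x$ away from $\pp$, such that every vector of $N_{x'}$ of length $\leq R$ lies in $N_{\pp}$.
\end{theorem}

Fix $R$ and $x$. A lattice $\Lambda \subset W^{\flat}$ determines a global lattice in $W$, which corresponds to $\Lambda$ at $\pp$ and agrees with $N_x$ elsewhere. By the \emph{short vectors of $\Lambda$} we mean the vectors of length $\leq R$ in this global lattice. For $z \in W^{\flat}$, put
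\[ \Lambda(z) \ := \ \{ w \in \Lambda \ | \ T(z,w) \in \oo \}. \]

\begin{lemma} \label{RandomLemma}
Let $\Lambda_1 \subset \Lambda_2$ be integral lattices in $W^{\flat}$, and let $z$ be uniformly distributed in a coset of $\Lambda_1^{\sharp}$. With probability at least $1 - (2R+1)^{\rho}/q$, every short vector of $\Lambda_2(z)$ is a short vector of $\Lambda_1$.
\end{lemma}
\begin{proof}
The global lattice attached to $\Lambda_2$ is integral, so $\Lambda_2$ has at most $(2R+1)^{\rho}$ short vectors. Take one that is not a short vector of $\Lambda_1$. One of its $d$ components $w \in W^{\flat}$ lies outside $\Lambda_1$. The linear map $z \mapsto T(z,w) \bmod \oo$ is then non-zero on $\Lambda_1^{\sharp}$, so its image has at least $q$ elements. Hence $T(z,w) \in \oo$ with probability at most $1/q$.
\end{proof}

Call $\Lambda \subset W^{\flat}$ \emph{admissible} if it is the preimage of a maximal lattice under some isometry $W^{\flat} \to V^{\flat}$. That maximal lattice may be taken to be $M^{\flat}$. To prove the theorem, it is therefore enough to find an admissible lattice that contains $N^{\flat}$ and has the same short vectors. Every maximal lattice in $W^{\flat}$ is admissible, since its image under $x$ lies in a maximal lattice, whose preimage is integral.

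\begin{proof}[Proof of Theorem \ref{LargeThm}]
Identify $W^{\flat}$ with its image under $x$, and let $U \subset V^{\flat}$ be its orthogonal complement. We shall use the following remark twice. Let $f, f' \in V^{\flat}$ be a hyperbolic pair, so $h(f,f) = h(f',f') = 0$ and $h(f,f') = 1$. If $M_0$ is a maximal lattice in $\{f,f'\}^{\perp}$, then $M_0 \perp (\oo f + \oo f')$ is maximal in $V^{\flat}$, because a self-dual sublattice splits off from every integral lattice.

\medskip
\noindent \fbox{Case 1: $U$ contains a hyperbolic pair $f, f'$}
\medskip

Choose $M_0 \supset N^{\flat}$, and put $\Lambda = M_0 \cap W^{\flat}$. For $z \in (N^{\flat})^{\sharp}$, the map $w \mapsto w + f \, T(z,w)$ is an isometry, and the preimage of $M_0 \perp (\oo f + \oo f')$ is $\Lambda(z)$. So $\Lambda(z)$ is admissible and contains $N^{\flat}$. Lemma \ref{RandomLemma} provides a suitable $z$ when $q$ is large.

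\medskip
Since $\dim U = kd \geq 2$, Case 1 applies whenever the form is alternating or $\pp$ splits in $E$. By the table and the definition of $c(D)$, two possibilities remain. In both $d=1$ and $U$ is anisotropic; it is either symmetric of dimension $4$, or Hermitian of dimension $2$ with $\pp$ inert. In these cases:
\begin{equation} \label{AdmEqn}
\text{if $0 \neq T(y,y) \in \oo$ and $\Lambda'$ is maximal in $y^{\perp} \subset W^{\flat}$, then $\oo y \perp \Lambda'$ is admissible.}
\end{equation}
Indeed, $E_\pp y \perp U$ has dimension $u+1$, so it contains a hyperbolic pair $f, f'$. Choose $M_0 \supset \Lambda'$. Let the isometry be the identity on $y^{\perp}$ and send $y$ to $f + \frac12 T(y,y) f'$. The preimage of $M_0 \perp (\oo f + \oo f')$ is $\oo y \perp \Lambda'$.

Choose an orthogonal basis $e_1, \dots, e_n$ of $N^{\flat}$. Put $a_j = \ord_{\pp} T(e_j, e_j)$ and $a = \max a_j$.

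\medskip
\noindent \fbox{Case 2: $U$ is anisotropic and $a \geq 2$}
\medskip

Let $\Lambda_0$ be spanned by the vectors $\varpi^{-\lfloor a_j/2 \rfloor} e_j$, so that $\varpi \Lambda_0^{\sharp} \subset \Lambda_0 \subset \Lambda_0^{\sharp}$. A random $z \in (N^{\flat})^{\sharp}$ has the form $\sum c_j \varpi^{-a_j} e_j$ with $c_j \in \oo$, and $\ord_\pp T(z,z) = -a$ with probability at least $1 - 2/q$. By Lemma \ref{RandomLemma}, we may fix such a $z$ for which $\Lambda_0(z)$ and $N^{\flat}$ have the same short vectors.

Write $a = 2b - \delta$ with $\delta \in \{0,1\}$, so that $b \geq 1 + \delta$. The vector $y = \varpi^b z$ satisfies
\[ y \in \Lambda_0, \qquad \ord_\pp T(y,y) = \delta, \qquad T(y, \Lambda_0) \subset \varpi^{\delta} \oo. \]
Thus $\oo y$ splits off from $\Lambda_0$. Enlarging its complement, we obtain an integral lattice $\Lambda = \oo y \perp \Lambda' \supset \Lambda_0$ with $\Lambda'$ maximal in $y^{\perp}$.

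By Lemma \ref{RandomLemma} again, there is a $z' = z + \zeta$, with $\zeta \in \Lambda_0^{\sharp}$, such that all short vectors of $\Lambda(z')$ are short vectors of $\Lambda_0$. As $\Lambda(z') \cap \Lambda_0 = \Lambda_0(z)$, the lattice $\Lambda(z')$ contains $N^{\flat}$ and has the same short vectors.

It remains to show that $\Lambda(z')$ is admissible. Put $y' = \varpi^b z' = y + \varpi^b \zeta$. From $\varpi \zeta \in \Lambda_0$ and $b \geq 1 + \delta$ we get
\[ y' \in \Lambda, \qquad T(y',y') \equiv T(y,y) \pmod{\varpi^{1+\delta}}, \qquad T(y', \Lambda) \subset \varpi^{\delta} \oo. \]
So $\Lambda = \oo y' \perp \Lambda''$ for some $\Lambda''$. The ratio $T(y',y')/T(y,y)$ is the square of a unit of $F_\pp$. By Witt's theorem $\Lambda''$ and $\Lambda'$ span isometric spaces, and their discriminants have the same valuation. Hence $\Lambda''$ is maximal. Now $\Lambda(z') = \oo \varpi^{b - \delta} y' \perp \Lambda''$ is admissible by \eqref{AdmEqn}.

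\medskip
\noindent \fbox{Case 3: $U$ is anisotropic and $a \leq 1$}
\medskip

Every integral $\Lambda \supset N^{\flat}$ now satisfies $\varpi \Lambda^{\sharp} \subset N^{\flat}$. The form $\varpi T$ makes $\Lambda^{\sharp}/\Lambda$ a non-degenerate space over $\oo/\varpi$. Its Witt class is the second residue class of $W^{\flat}$. Since $V^{\flat}$ contains a self-dual lattice, this is the negative of the second residue class of $U$. Its anisotropic part therefore has dimension $\tau = 2$ in the symmetric case and $\tau = 1$ in the Hermitian case. The lattice $\Lambda$ is maximal exactly when $\dim \Lambda^{\sharp}/\Lambda = \tau$.

If $N^{\flat}$ is maximal, we are done. Otherwise choose a maximal $\Lambda \supsetneq N^{\flat}$. A random $z \in (N^{\flat})^{\sharp}$ lies in $\Lambda^{\sharp}$ with probability at most $1/q$. So by Lemma \ref{RandomLemma} there is a lattice $\Lambda_1 = \Lambda(z) \supset N^{\flat}$, of colength one in $\Lambda$, with the same short vectors as $N^{\flat}$.

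The space $\Lambda_1^{\sharp}/\Lambda_1$ has dimension $\tau + 2$ and Witt index one. In the symmetric case it has $I = q^4$ elements and $q^2+1$ isotropic lines. In the Hermitian case it has $I = q^6$ elements and $q^3+1$ isotropic lines. These lines give more than $I^{1/2}$ maximal lattices, any two of which meet in $\Lambda_1$. The short vectors of a maximal lattice satisfy $|w|^2 \in \Z$. By Lemma \ref{CountLemma}, applied to the global lattices attached to $\Lambda_1 \subset \Lambda_1^{\sharp}$, there are fewer than $I^{1/2}$ such vectors altogether when $q$ is large. Hence one of these maximal lattices has the same short vectors as $\Lambda_1$, and so as $N^{\flat}$.
\end{proof}

\section{Polynomial deformations at a fixed prime}

This section is devoted to the proof of the following result.

\begin{theorem} \label{SatThm}
For each $R$ there is a constant $C$ such that, if $\min(T) \geq C$ and $\Omega_T \neq \emptyset$, then $\lambda_1(N_x) > R$ for some $x \in \Omega_T$.
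\end{theorem}

For $D = \Q$, this contains Kitaoka's assertion $(\mathrm R_{m,n})$, as recalled in \cite{SP}, in all codimensions $\geq 4$. We need two preliminary results. Let $\pp$ be any finite prime of $F$, lying over $p$. For a linear map $y \colon D_\pp^{\ell} \to V_\pp$, we write $\wedge y$ for the exterior product, over $\Q_p$, of the images of a fixed $\Z_p$-basis of $\OO_\pp^{\ell}$. We measure it with the norm defined by $M_\pp$. If $y$ is injective, then $\| \wedge y \|$ is the generalized index $[\OO_\pp^{\ell} : y^{-1}(M_\pp)]$.

\begin{proposition} \label{DeformProp}
Let $T_i$ be a sequence of positive definite forms on $W$, let $x_i \in \Omega_\pp$ be an isometry for $T_i$, and let $s_i \colon D^{\ell} \to W$ be linear. Suppose that $s_i^* T_i$ is a non-degenerate form independent of $i$. Suppose also that, $\pp$-adically, the maps $x_i s_i$ are bounded and the maps $s_i$ are not.

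Then, after passing to a subsequence, there are polynomial maps $t \mapsto x_i(t)$ from $\Z_p$ to $\Omega_\pp$, of degree at most two, such that $x_i(0) = x_i$, each $x_i(t)$ is an isometry for $T_i$, and
\[ \sup_{t \in \Z_p} \, \| \wedge (x_i(t) s_i) \| \ \longrightarrow \ \infty. \]
\end{proposition}
\begin{proof}
We pass to subsequences without further comment. We may assume that $\| s_i \| \to \infty$, $x_i \to x_\infty$ and $x_i s_i \to z$. Since $z^* h = s_i^* T_i$, the map $z$ is injective and its image $Z$ is non-degenerate.

It suffices to construct isometries $x_i + t a_i + t^2 b_i$, for all $t \in \Q_p$, such that
\begin{equation} \label{GoalEqn}
a_i \to 0, \quad b_i \to 0, \quad a_i s_i \to a, \quad b_i s_i \to b, \quad \text{and} \quad \mathrm{im}(a) + \mathrm{im}(b) \not\subset Z.
\end{equation}
Indeed, the polynomial $\wedge(z + ta + t^2 b)$ is then non-constant, as otherwise $z + ta + t^2b$ would have image $Z$ for all $t$. So it is unbounded on $\Q_p$. For fixed $j$ and large $i$, the $i$'th family maps $p^{-j}\Z_p$ into $\Omega_\pp$. We replace $t$ by $p^{-j_i} t$, where $j_i \to \infty$ slowly enough.

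Suppose first that $\pp$ splits in $E$. The two central idempotents of $D_\pp$ give decompositions $V_\pp = V' \oplus V''$ and $W_\pp = W' \oplus W''$ into totally isotropic parts. We may assume that the $W'$-component of $s_i$ is unbounded. By Morita equivalence we regard $V'$ and $W'$ as vector spaces over a division algebra. Choose a linear form $\phi$ on $W'$, extended by zero on $W''$, with $\| \phi s_i \| \to \infty$. Choose a non-zero $v_i \in V'$ orthogonal to $x_i(W_\pp)$, and scale it so that $p^{-1} \leq \| v_i \phi s_i \| \leq 1$. The maps $x_i + t \, v_i \phi$ are isometries, and $v_i \to 0$. The limit $a$ of $v_i \phi s_i$ is non-zero, with image in $Z^{\perp}$. This gives \eqref{GoalEqn} with $b_i = 0$.

Now let $E_\pp$ be a field, and work with the $\epsilon$-Hermitian spaces over $\Delta$ of \S 2. Choose a linear form $\phi \colon W^{\flat} \to \Delta$ with $\| \phi s_i \| \to \infty$, and put
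\[ U_i := x_i(W^{\flat})^{\perp} \ \subset \ A_i := x_i(\ker \phi)^{\perp}. \]
The space $U_i$ is non-degenerate of dimension $\kappa$, and $\dim A_i = \kappa + 1 > u$. There is an isotropic vector $f_i \in A_i \setminus U_i$. For if $A_i$ is degenerate, any non-zero vector of its radical will do. If not, then $A_i$ is isotropic, and hence is spanned by isotropic vectors.

Scale $f_i$ so that $f_i \to f \neq 0$. We have $h(f_i, x_i w) = \beta_i \phi(w)$ with $0 \neq \beta_i \in \Delta$. The maps $\beta_i \phi s_i = h(f_i, x_i s_i(\cdot))$ are bounded, so $\beta_i \to 0$. Thus $f$ is orthogonal to the image of $x_\infty$. Note also that a non-zero limit $v$ of vectors $v_i \in U_i$ is orthogonal both to the image of $x_\infty$ and to $Z$. In particular $v \notin Z$.

For an isotropic vector $f$ and a vector $v \perp f$, the endomorphism
\[ \nu_{f,v}(w) \ := \ v \, h(f,w) \ - \ \epsilon f \, h(v,w) \]
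is skew-adjoint, and its cube is zero. Hence $\exp(t \nu_{f,v})$ is an isometry of $V^{\flat}$, quadratic in $t$; these are the Eichler transformations.

\medskip
\noindent \fbox{Case 1: $f \in Z$}
\medskip

Choose $v_i \in U_i$ with $v_i \to v \neq 0$. Then $v \perp f$. Put $\nu = \nu_{f,v}$, and consider the family $\exp(t\nu) x_i$. Since $\nu x_\infty = 0$, its coefficients $a_i$ and $b_i$ tend to zero. The map $a = \nu z = v \, h(f, z(\cdot))$ is non-zero because $Z$ is non-degenerate. Its image is $v\Delta \not\subset Z$.

\medskip
\noindent \fbox{Case 2: $f \notin Z$}
\medskip

If $\kappa \geq 2$, choose $v_i \in U_i \cap f_i^{\perp}$ with $v_i \to v \neq 0$, and put $\nu_i = \nu_{f_i, v_i}$. Then
\[ \nu_i x_i = v_i \beta_i \phi, \qquad \nu_i^2 x_i = -\epsilon f_i \, h(v_i, v_i) \beta_i \phi. \]
If $\kappa = 1$, the form is Hermitian over the quaternions. Fix a non-zero pure quaternion $\alpha$, and put $\nu_i(w) = f_i \alpha \, h(f_i, w)$. This map is skew-adjoint, $\nu_i^2 = 0$, and $\nu_i x_i = f_i \alpha \beta_i \phi$.

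In either situation $\exp(t \nu_i) x_i = x_i + t a_i + t^2 b_i$, where $a_i \neq 0$ and each of $a_i, b_i$ has the form $\xi \phi$ with $\xi$ a multiple of $v_i$ or of $f_i$. Multiply $\nu_i$ by a power of $p$ so that
\[ p^{-2} \ \leq \ \max( \| a_i s_i \|, \| b_i s_i \|) \ \leq \ 1. \]
Since $\| \phi s_i \| \to \infty$, this forces $a_i \to 0$ and $b_i \to 0$. One of the limits $a, b$ is non-zero, and its image is $v \Delta$ or $f \Delta$. Neither line lies in $Z$.
\end{proof}

The next lemma is a special case of the non-divergence estimate of Kleinbock and Tomanov \cite{KT}, which extends that of \cite{KM}. We include the argument, as it is short in the ultrametric setting.

\begin{lemma} \label{NondivLemma}
Let $(L_t)_{t \in \Z_p}$ be lattices in a rational vector space of dimension $e$ with a Euclidean structure. For a non-zero subspace $Y$, put $c_Y(t) = \covol(L_t \cap Y)$. Suppose that each $c_Y$ is a constant multiple of the maximum of the $p$-adic absolute values of finitely many polynomials of degree $\leq \delta$. Suppose also that $\sup_t c_Y(t) \geq K \geq 1$ for all $Y$. Then $\lambda_1(L_t) \gg_{p,e,\delta} K^{1/e}$ for some $t$.
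\end{lemma}
\begin{proof}
After rescaling the Euclidean structure we may take $K=1$. For a ball $B$, let $B^+ \supset B$ be the ball of $p$ times its radius. By Lagrange interpolation, there is an $A = A(p, \delta) \geq 1$ such that, for $0 < \eta < 1$,
\[ \sup_{B^+} c_Y \leq A \sup_B c_Y, \qquad \mathrm{vol} \{ t \in B \ | \ c_Y(t) < \eta \sup_B c_Y \} \ \leq \ A \eta^{1/\delta} \, \mathrm{vol}(B). \]
Let $\mathcal P$ be a set of non-zero subspaces. Call $t$ \emph{good for $\mathcal P$} if there is a chain $\mathcal F \subset \mathcal P$, possibly empty, such that $c_Y(t) \leq A$ for $Y \in \mathcal F$, and $c_Y(t) \geq \eta$ for each $Y \in \mathcal P$ that is comparable with all members of $\mathcal F$.

Suppose that chains in $\mathcal P$ have at most $j$ members, and that $\sup_B c_Y \geq 1$ for all $Y \in \mathcal P$. We claim that the points of $B$ that are not good have volume at most $j A \eta^{1/\delta} \, \mathrm{vol}(B)$. This is clear for $j=0$. If $t \in B$ is not good, then $c_Y(t) < 1$ for some $Y \in \mathcal P$. Let $B_t \subsetneq B$ be the largest ball around $t$ on which some $c_{Y_t}$, with $Y_t \in \mathcal P$, has supremum less than $1$. On $B_t^+$ we have $c_{Y_t} \leq A$, while $c_Y$ has supremum at least $1$ for every $Y \in \mathcal P$. Let $\mathcal P_t$ consist of the members of $\mathcal P \setminus \{Y_t\}$ comparable with $Y_t$. A point of $B_t^+$ that is good for $\mathcal P_t$, and at which $c_{Y_t} \geq \eta$, is good for $\mathcal P$. By induction, the points that are not good make up a proportion at most $j A \eta^{1/\delta}$ of $B_t^+$. The maximal balls among the $B_t^+$ are disjoint, and the claim follows.

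Take for $\mathcal P$ the set of all non-zero subspaces, and fix $\eta$ with $e A \eta^{1/\delta} < 1$. There is then a good $t \in \Z_p$, with chain $\mathcal F$. Given $0 \neq w \in L_t$, let $Y$ be the largest member of $\mathcal F \cup \{0\}$ that does not contain $w$. The space $Y + \Q w$ is comparable with all members of $\mathcal F$, so $\eta \leq c_{Y + \Q w}(t) \leq A |w|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SatThm}]
Suppose the theorem is false. Then there are forms $T_i$ with $\min(T_i) \to \infty$ and $\Omega_{T_i} \neq \emptyset$, such that $\lambda_1(N_x)$ is bounded over all $i$ and all $x \in \Omega_{T_i}$. Let $r \leq \rho$ be the largest integer for which there is a bound
\begin{equation} \label{MaxRankEqn}
\lambda_r(N_x) \ \leq \ R_0 \qquad \text{for all } i \text{ and all } x \in \Omega_{T_i}.
\end{equation}
If $r < \rho$, pass to a subsequence and choose $x_i \in \Omega_{T_i}$ with $\lambda_{r+1}(N_{x_i}) \to \infty$. If $r = \rho$, choose $x_i$ arbitrarily.

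Let $W_i$ be the $\Q$-span of the vectors of length $\leq R_0$ in $N_{x_i}$. For large $i$ it has dimension $r$, and by Lemma \ref{BoundLemma} it is a $D$-subspace. A $D$-basis chosen among these vectors gives an isomorphism $s_i \colon D^{\ell} \to W_i$ with $s_i(\OO^{\ell}) \subset N_{x_i}$. Its Gram matrix has bounded entries in $\OO$, so we may assume that $s_i^* T_i$ is independent of $i$.

We first show that $N_{x_i} \cap W_i \subset N_\pp$ for all $\pp$ outside a finite set independent of $i$. Apply Theorem \ref{LargeThm} to $x_i$, with $R = R_0$, to obtain $x'$. By \eqref{MaxRankEqn}, $N_{x'}$ contains $r$ independent vectors of length $\leq R_0$. They lie in $N_\pp$, hence in $N_{x_i}$, and hence in $W_i$. They span a sublattice of $N_{x_i} \cap W_i$ of index at most $R_0^r$. This index is invertible at $\pp$ once the residue characteristic exceeds $R_0^r$, which proves the assertion.

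If the $s_i$ were bounded at each of the remaining primes, then a fixed integer multiple of $s_i(1, 0, \dots, 0)$ would lie in $N$ for all $i$. This contradicts $\min(T_i) \to \infty$. So there is a prime $\pp$ at which Proposition \ref{DeformProp} applies. Keeping the other components of $x_i$, we obtain families $x_i(t) \in \Omega_{T_i}$. Since $\| \wedge (x_{i} s_i) \| \leq 1$ at $\pp$,
\begin{equation} \label{CovolEqn}
\sup_t \, \covol(N_{x_i(t)} \cap W_i) \ = \ \covol(N_{x_i} \cap W_i) \cdot \sup_t \frac{\| \wedge (x_i(t) s_i) \|}{\| \wedge (x_i s_i) \|} \ \longrightarrow \ \infty.
\end{equation}

Consider the lattices $L_t = \bigwedge^r_{\Z} N_{x_i(t)}$ in $\bigwedge^r_{\Q} W$. The map $x_i(t)$ carries $\widehat N_{x_i(t)}$ onto a direct summand of the $\widehat\Z$-module $\widehat M$. So $L_t$ is the preimage of $\bigwedge^r \widehat M$ under $\bigwedge^r x_i(t)$. Consequently $c_Y(t)$ is a constant multiple of the $p$-adic norm of the exterior product of the images of a basis of $Y$. The coordinates of this product are polynomials in $t$ of bounded degree.

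For the line $Y = \bigwedge^r W_i$, the supremum of $c_Y$ tends to infinity by \eqref{CovolEqn}. If $r = \rho$, this is the only non-zero subspace. If $r < \rho$, then by \eqref{RedEqn} every vector of $L_0$ off this line has length $\gg \lambda_{r+1}(N_{x_i})$, and every non-zero vector of $L_0$ has length $\geq 1$. Taking a reduced basis of $L_0 \cap Y$, we find that $c_Y(0) \gg \lambda_{r+1}(N_{x_i})$ for every other $Y$.

Lemma \ref{NondivLemma} now gives $t_i \in \Z_p$ with $\lambda_1(L_{t_i}) \to \infty$. But \eqref{MaxRankEqn} implies $\lambda_1(L_{t_i}) \leq R_0^r$, a contradiction.
\end{proof}

\section{Global representations and polarizations}

We now show that a local solution whose saturation has large minimum gives rise to a global one. For quadratic forms, this step is the argument of \cite{EV} and \cite[\S 2]{ELMW}.

\subsection{Preliminaries on adelic orbits}

For a subspace $U \subset V$, let $\su(U)$ be the derived algebra of the Lie algebra of skew-adjoint $D$-linear endomorphisms of $U$. We extend its elements by zero on $U^{\perp}$. Let $G$ be the simply connected $\Q$-group with Lie algebra $\su(V)$. It acts on $V$, and $G(\R)$ is compact.

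The variety $X_T$ is a homogeneous space under $G$. Over $\overline{\Q}$, the stabilizer of a point is a product of copies of $\mathrm{Spin}_{kd}$ in types I and II, of $\mathrm{Sp}_{kd}$ in type III, and of $\mathrm{SL}_{kd}$ in type IV. As $k \geq c(D)$, it is semisimple and simply connected. For $y \in X_T(\Q)$ we denote the stabilizer by $H_y$. Its Lie algebra is $\su(y(W)^{\perp})$.

Fix a compact open subgroup $K \subset G(\A_f)$ that preserves $\Omega$, and a compact set $\mathcal K$ with $G(\A_f) = G(\Q) \mathcal K$.

\begin{lemma} \label{HasseLemma}
Every $x \in X_T(\A_f)$ can be written as $x = g^{-1} y$ with $g \in \mathcal K$ and $y \in X_T(\Q)$.
\end{lemma}
\begin{proof}
Both forms are positive definite, so $X_T(\R) \neq \emptyset$. A homogeneous space of a semisimple simply connected group, with semisimple simply connected geometric stabilizers, satisfies the Hasse principle \cite[\S 7]{Bor}. So there is a point $y_0 \in X_T(\Q)$. By Kneser's theorem $H^1(\Q_p, H_{y_0})$ is trivial, so $G(\Q_p)$ is transitive on $X_T(\Q_p)$. By Lang's theorem and Hensel's lemma, $G(\Z_p)$ is transitive on $X_T(\Z_p)$ for almost all $p$; see \cite[Ch.\ 6]{PR} for both results. Thus $x = (\gamma g)^{-1} y_0$ with $\gamma \in G(\Q)$ and $g \in \mathcal K$, and we take $y = \gamma^{-1} y_0$.
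\end{proof}

Embed $G$ in a special linear group over $\Q$. For a $\Q$-subgroup $L \subset G$, let $v_L$ be a non-zero rational vector in the top exterior power of $\Lie(L)$. For $g \in G(\A)$, put
\[ \cpl(L,g) \ := \ \prod_{p \leq \infty} \| \mathrm{Ad}(g_p)^{-1} v_L \|_p, \]
where the norms are induced by the maximum norm on matrices.

\begin{theorem}[{\cite[Theorem 1.1]{ELMW}}] \label{ELMWThm}
Let $G$ be a semisimple, simply connected, anisotropic $\Q$-group. There is a $\delta > 0$ with the following property. Let $f$ be a $C^1$ function on $G(\Q) \backslash G(\A)$ that is invariant under a compact open subgroup of $G(\A_f)$. Then for every semisimple simply connected $\Q$-subgroup $H \subsetneq G$ and every $g \in G(\A)$,
\[ \Big| \int_{H(\Q) \backslash H(\A)} f(\eta g) \, \mathrm d\eta \ - \ \int_{G(\Q) \backslash G(\A)} f \ \Big| \ \ll_{G,f} \ \Big( \min_{L} \, \cpl(L,g) \Big)^{-\delta}. \]
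Here both measures are the invariant probability measures, and $L$ runs over the semisimple $\Q$-subgroups with $H \subset L \subsetneq G$.
\end{theorem}

\begin{corollary} \label{FiniteCor}
There is a finite set $\mathcal L$ of proper $\Q$-subalgebras of $\su(V)$ with the following property. Suppose $X_T(\Q) \cap \Omega = \emptyset$, and let $x = g^{-1} y \in \Omega_T$ be written as in Lemma \ref{HasseLemma}. Then $\su(y(W)^{\perp})$ is contained in a member of $\mathcal L$.
\end{corollary}
\begin{proof}
If $\eta g = \gamma g'$ with $\eta \in H_y(\A_f)$, $\gamma \in G(\Q)$ and $g' \in K$, then $\gamma^{-1} y = g' x$ lies in $X_T(\Q) \cap \Omega$. Hence the characteristic function of $G(\Q) G(\R) K$ vanishes on $H_y(\A) g$. By Theorem \ref{ELMWThm}, $H_y$ lies in a proper subgroup $L$ with $\cpl(L,g)$ bounded. Since $g \in \mathcal K$, the height of the rational subspace $\Lie(L)$ is bounded. There are only finitely many such subspaces.
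\end{proof}

\subsection{Intermediate Lie algebras and the local-global principle}

We call the case where $D$ is a CM field and $k=2$ \emph{exceptional}.

\begin{lemma} \label{LieLemma}
Let $\lie l \subsetneq \su(V)$ be a $\Q$-subalgebra, and let $\mathcal U$ be the set of $k$-dimensional subspaces $U \subset V$ with $\su(U) \subset \lie l$. Then one of the following holds.
\begin{enumerate}
\item[(i)] There are two non-zero vectors of $V$ such that each $U \in \mathcal U$ is orthogonal to one of them.
\item[(ii)] We are in the exceptional case, and there is a non-degenerate alternating $E$-bilinear form $\omega$ on $V$ with $\omega(U, U^{\perp}) = 0$ for all $U \in \mathcal U$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\mathcal U \neq \emptyset$ and that $\lie l$ is generated by the $\su(U)$ for $U \in \mathcal U$. In particular $\lie l$ is an $F$-subspace.

Let $U'$ be any subspace of dimension $\geq k$. The standard representations of $\lie{so}_j$ for $j \geq 3$, of $\lie{sp}_j$, and of $\lie{sl}_j$ for $j \geq 2$ are irreducible, and the last is not self-dual for $j \geq 3$. Extending scalars, we deduce three facts. First, $\su(U') V$ spans $U'$. Second, the commutant of $\su(U')$ in $\End_D(U')$ is $E$. Third, outside the exceptional case, $\su(U')$ generates $\End_D(U')$ as a ring.

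Suppose that $\lie l$ preserves a $D$-subspace $U' \neq 0, V$. The orthogonal projection onto $U'$ commutes with $\lie l$. It therefore preserves each $U \in \mathcal U$ and acts on it by a scalar, which is $0$ or $1$. Thus $U$ is orthogonal to $U'$ or to $U'^{\perp}$, and (i) holds. So we assume from now on that there is no such subspace.

Suppose we are not in the exceptional case. Let $U'$ be maximal among the subspaces of dimension $\geq k$ with $\su(U') \subset \lie l$; then $U' \neq V$. For $b \in \Hom_D(U', U'^{\perp})$, let $b^{\dagger}$ be its adjoint, and put
\[ \xi_b \ := \ \begin{pmatrix} 0 & -b^{\dagger} \\ b & 0 \end{pmatrix} \quad \text{on } U' \oplus U'^{\perp}, \qquad \lie b \ := \ \{ b \ | \ \xi_b \in \lie l \}. \]
If $\xi \in \lie l$ has lower left block $b$, and $\sigma \in \su(U')$, then $[\xi, \sigma] - \xi_{b\sigma} \in \su(U')$. So $b \sigma \in \lie b$. Since $\lie l$ does not preserve $U'$, this shows that $\lie b \neq 0$. It also shows that $\lie b$ is a right $\End_D(U')$-module. Hence $\lie b \supset \Hom_D(U', vD)$ for some non-zero $v \in U'^{\perp}$.

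Let $\lie m$ be the space of the corresponding $\xi_b$. It is the odd part of a $\Z/2$-grading of $\su(U' \oplus vD)$, so $\lie m + [\lie m, \lie m]$ is an ideal of that algebra. That algebra is simple over $F$, since in the orthogonal cases the standard representation has dimension at least $5$. It is therefore contained in $\lie l$, which contradicts the choice of $U'$.

So we are in the exceptional case. An $E$-linear endomorphism of $V$ that commutes with $\lie l$ acts by a scalar on some $U \in \mathcal U$, and hence on the irreducible module $V$. Thus $\lie l \otimes_F \C$ is a proper irreducible subalgebra of $\lie{sl}(V \otimes_E \C)$. It contains a nilpotent endomorphism of rank one, because it contains $\lie{sl}(U \otimes_E \C)$. By a theorem of Kazhdan and Margulis \cite[Theorem 1.5]{Katz}, an irreducible subalgebra of a special linear Lie algebra over $\C$ that is normalized by a transvection is special linear or symplectic. So $\lie l$ preserves a non-zero alternating form $\omega$. We may take $\omega$ to be defined over $E$, and it is non-degenerate by irreducibility. Finally $\omega(U, U^{\perp}) = 0$, because $\su(U) U$ spans $U$ and $\su(U)$ kills $U^{\perp}$.
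\end{proof}

\begin{theorem} \label{GlobalThm}
There is a constant $R$ such that, if $X_T(\Q) \cap \Omega = \emptyset$, then $\lambda_1(N_x) \leq R$ for all $x \in \Omega_T$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{LieLemma} to the members of $\mathcal L$. We obtain a finite set $\mathcal S$ of non-zero vectors, and a finite set $\mathcal J$ of alternating forms, which is empty outside the exceptional case. Suppose that $X_T(\Q) \cap \Omega = \emptyset$, and let $x = g^{-1} y \in \Omega_T$. By Corollary \ref{FiniteCor}, either $y(W)$ meets $\mathcal S$, or
\begin{equation} \label{SympEqn}
\omega\big(y(W), \, y(W)^{\perp}\big) = 0 \qquad \text{for some } \omega \in \mathcal J.
\end{equation}
If $y(w) \in \mathcal S$, then $|w|$ is bounded, and $x(w) = g^{-1} y(w)$ lies in a fixed compact set. So a fixed integer multiple of $w$ lies in $N_x$. This proves the theorem outside the exceptional case.

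In the exceptional case, let $\mathcal Z_0$ be the group of $\zeta \in \widehat{\OO}_E^{\times}$ with $\zeta \zeta^* = 1$ and $\zeta \Omega = \Omega$. It has arbitrarily large finite subsets $\mathcal Z$ such that
\begin{equation} \label{IdeleEqn}
(\zeta/\zeta')^m - 1 \ \text{ is an id\`ele for all distinct } \zeta, \zeta' \in \mathcal Z.
\end{equation}
Indeed, at almost all primes the local factor of $\mathcal Z_0$ reduces onto a cyclic group of order $q \pm 1$. When $q$ is large, we choose components whose $m$'th powers have distinct reductions. At each of the finitely many other primes the local factor is infinite, and we choose components with distinct $m$'th powers. The size of $\mathcal Z$ will be fixed below.

For $\zeta \in \mathcal Z$ we have $\zeta x \in \Omega_T$ and $N_{\zeta x} = N_x$. Write $\zeta x = g_\zeta^{-1} y_\zeta$. By the first paragraph, we may assume that each $y_\zeta$ satisfies \eqref{SympEqn} for some $\omega_\zeta \in \mathcal J$.

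Write $\omega_\zeta(v,v') = h(J v, v')$. The $\Q$-linear map $J$ lies in a fixed finite set, is skew-adjoint for $\Tr h$, and preserves $y_\zeta(W)$. So $J y_\zeta = y_\zeta J_\zeta$ for a skew-adjoint endomorphism $J_\zeta$ of $W$ of bounded norm. There is a fixed integer $a \geq 1$ with $a J (g \widehat M) \subset g \widehat M$ for all $g \in \mathcal K$, and then $a J_\zeta$ preserves $N_x$. The skew-adjoint endomorphisms of $N_x$ form an integral lattice under the positive definite form $-\mathrm{tr}(\phi \phi')$. Hence, for given $T$ and $x$, the number of possible pairs $(\omega_\zeta, J_\zeta)$ is at most a constant that does not depend on $\mathcal Z$.

Fix $\mathcal Z$ with more elements than this constant. There are then $\zeta \neq \zeta'$ with $\omega_\zeta = \omega_{\zeta'} =: \omega$ and $J_\zeta = J_{\zeta'}$, so that $y_\zeta^* \omega = y_{\zeta'}^* \omega$. Put
\[ \theta := \zeta/\zeta', \qquad \omega_1 := g_\zeta^* \, \omega, \qquad \omega_2 := g_{\zeta'}^* \, \omega, \]
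and let $\pi$ be the orthogonal projection of $V \otimes \A_f$ onto the image of $x$. By \eqref{SympEqn}, the image and the kernel of $\pi$ are orthogonal for both $\omega_1$ and $\omega_2$; in particular $n$ is even. On the image, $\omega_2 = \theta^2 \omega_1$. The kernel has rank two, so there too $\omega_2$ is a scalar multiple of $\omega_1$. The two forms have the same Pfaffian, because $g_\zeta$ and $g_{\zeta'}$ have determinant one. So the second scalar is $\theta^{-n}$.

Define $\Phi$ by $\omega_2(v,v') = \omega_1(\Phi v, v')$. It lies in a fixed compact set, and we have shown that
\[ \Phi = \theta^2 \pi + \theta^{-n}(1 - \pi), \qquad \text{whence} \qquad (\theta^m - 1) \, \pi = \theta^n \Phi - 1. \]
By \eqref{IdeleEqn}, $\pi$ lies in a fixed compact set. Let $M^{\vee}$ and $N_x^{\vee}$ be the duals for the Euclidean forms. The dual of a primitive sublattice is the projection of the dual, so $x(\widehat N_x^{\vee}) = \pi(\widehat M^{\vee})$. Therefore a fixed integer multiplies $N_x^{\vee}$ into $N_x$. The covolume of $N_x$ is thus bounded, and by Minkowski's theorem so is $\lambda_1(N_x)$.
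\end{proof}

\begin{corollary}
The Main Theorem holds.
\end{corollary}
\begin{proof}
Let $R$ be as in Theorem \ref{GlobalThm}, and let $C$ be the corresponding constant of Theorem \ref{SatThm}. If $\min(T) \geq C$ and $\Omega_T \neq \emptyset$, then $\lambda_1(N_x) > R$ for some $x \in \Omega_T$. Hence $X_T(\Q) \cap \Omega \neq \emptyset$.
\end{proof}

\subsection{Applications and optimality} \label{AppSec}

From here on $\OO$ may be any order of $D$. By a \emph{definite $\OO$-lattice of rank $n$} we mean an $\OO$-stable lattice in a positive definite Hermitian space of dimension $n$. One lattice is \emph{represented} by another if an isometry carries the first into the second.

\begin{corollary} \label{LatticeCor}
Let $M$ be a definite $\OO$-lattice of rank $m \geq n + c(D)$. Then $M$ represents every definite $\OO$-lattice of rank $n$ and sufficiently large minimum that it represents at every finite prime.
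\end{corollary}
\begin{proof}
By the Jordan--Zassenhaus theorem, there are only finitely many possibilities for the underlying $\OO$-module $N$. For each of them, take $\Omega = \Hom_{\OO}(N,M) \otimes \widehat\Z$.
\end{proof}

\begin{corollary} \label{PolCor}
Let $A$ and $B$ be abelian varieties over a field, and let $\lambda$ be a polarization of $A$. Suppose that, for each simple isogeny factor $S$ of $B$, the multiplicity of $S$ in $A$ exceeds its multiplicity in $B$ by at least $c(\End(S) \otimes \Q)$. Then there is a constant $C$ with the following property.

Let $\mu$ be a polarization of $B$ whose restriction to every non-zero abelian subvariety has degree at least $C$. If the equation $f^{\vee} \lambda f = \mu$ has a solution in $\Hom(B,A) \otimes \Z_p$ for every prime $p$, then it has a solution in $\Hom(B,A)$.
\end{corollary}
\begin{proof}
For each $S$, fix a polarization $\lambda_S$, and give $D_S = \End(S) \otimes \Q$ its Rosati involution. The right $D_S$-spaces $V_S = \Hom(S,A) \otimes \Q$ and $W_S = \Hom(S,B) \otimes \Q$ have the two multiplicities as their dimensions. They carry the positive definite forms
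\[ h(v,v') = \lambda_S^{-1} v^{\vee} \lambda v' \qquad \text{and} \qquad T(w,w') = \lambda_S^{-1} w^{\vee} \mu w'. \]
We have $\Hom(B,A) \otimes \Q = \prod_S \Hom_{D_S}(W_S, V_S)$. The equation $f^{\vee} \lambda f = \mu$ says that each component of $f$ is an isometry. The set $\Hom(B,A) \otimes \widehat\Z$ is a finite union of products $\prod_S \Omega_S$ of compact open sets.

For a non-zero $w \in \Hom(S,B)$, the degree of $\mu$ on $w(S)$ is at most $\deg(w^{\vee} \mu w) = \deg(\lambda_S) \deg T(w,w)$. By Lemma \ref{BoundLemma}, this is bounded in terms of $|w|$. So $\min(T)$ is large when $C$ is large, and the Main Theorem applies to each $\Omega_S$.
\end{proof}

In the following case there are no local conditions at all.

\begin{corollary} \label{QuatCor}
Let $\OO$ be a maximal order in a totally definite quaternion algebra, and let $S \in \mathrm{GL}_{n+1}(\OO)$ be a positive definite Hermitian matrix. Every positive definite Hermitian matrix $T \in \mathrm{M}_n(\OO)$ of sufficiently large minimum has the form ${}^t X^* S X$ with $X \in \mathrm{M}_{n+1,n}(\OO)$.
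\end{corollary}
\begin{proof}
Every non-degenerate Hermitian matrix over $\OO_\pp$ has the form ${}^t Y^* Y$ with $Y$ a square matrix over $\OO_\pp$. At a split prime, this is the normal form for alternating matrices. At a ramified prime, the matrix is equivalent to an orthogonal sum of scalars and blocks $\left( \begin{smallmatrix} 0 & \alpha \\ \alpha^* & 0 \end{smallmatrix} \right)$, and unimodular matrices are equivalent to the identity \cite[\S 6]{Jac}. Each scalar is a reduced norm, and each block is the Gram matrix of a sublattice of $\left( \begin{smallmatrix} 0 & 1 \\ 1 & 0 \end{smallmatrix} \right)$. For the matrix $S$, the factor $Y$ is invertible. Hence $S$ represents $T$ at every prime, and Corollary \ref{LatticeCor} applies.
\end{proof}

For example, let $\mathcal E$ be a supersingular elliptic curve over $\overline{\mathbb F}_p$, and fix any principal polarization of $\mathcal E^{n+1}$. Every polarization of $\mathcal E^n$ that has large degree on all elliptic subvarieties is a pullback of it.

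We finish by showing that the codimension cannot be lowered, even without congruence conditions. For $D = \Q$ such examples are due to Kitaoka \cite{Ki1}. The mechanism is the classical one of an anisotropic prime.

\begin{proposition} \label{SharpProp}
Suppose that $D$ is of type I or II, or is a CM field, or is of type III and ramified at some finite prime. Let $\OO \subset D$ be a maximal order, let $n \geq 1$, and suppose $m = n + c(D) - 1 \geq 2$. There is a definite $\OO$-lattice $M$ of rank $m$ that represents locally, but not globally, lattices of rank $n$ and arbitrarily large minimum.
\end{proposition}
\begin{proof}
There is a prime $\pp$, lying over $p$, such that $D_\pp$ is a division algebra and the table in \S 2 gives $u = c(D)$. Applying weak approximation to the entries of a diagonal form, we find a positive definite space $V_0$ of dimension $c(D)$ that is anisotropic at $\pp$. Let $V_1$ be a positive definite space of dimension $n-1$. Choose a non-zero $v_0 \in V_0$ and an $\OO$-lattice $N_1 \subset V_1$, and put
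\[ V = V_0 \perp V_1, \qquad W = v_0 D \perp V_1, \qquad N = v_0 \OO \perp N_1. \]
Let $M^0 \supset N$ be an $\OO$-lattice in $V$.

The isometries $y \colon (W_\pp, h) \to V_\pp$ with $y(N_1) \subset M^0_\pp$ form a bounded set. Otherwise, rescaling $y(v_0)$ and passing to a limit, we would find a non-zero isotropic vector orthogonal to an isometric copy of $V_{1,\pp}$. By Witt's theorem, $V_{0,\pp}$ would be isotropic.

Let $\Sigma$ be the set of vectors $y(v_0)$, where $y \colon (W,h) \to V$ runs over the global isometries such that $y(N_1) \subset M^0_\pp$ and $y(v_0)$ lies in $M^0$ at all primes other than $\pp$. These vectors have a fixed length and bounded denominators, so $\Sigma$ is finite.

Fix a prime $\qq$ over a rational prime $\ell \neq p$. As $m \geq 2$, the stabilizer of $v_0 D_\qq$ has positive codimension in the isometry group of $V_\qq$. So there is an automorphism $g$ of the Hermitian lattice $M^0_\qq$ with $\Sigma \cap g(v_0) D_\qq = \emptyset$. Let $M$ agree with $M^0$ away from $\qq$, and put
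\[ M_\qq \ := \ g(v_0) \OO_\qq + \ell^s M^0_\qq, \]
where $s$ is so large that $\Sigma \cap M_\qq = \emptyset$.

Let $\alpha \in F$ generate a positive power of $\pp$. Let $\phi_j$ be the automorphism of $W$ that acts by $\alpha^j$ on $v_0 D$ and by $\ell^j$ on $V_1$, and put $T_j = \phi_j^* h$. Since $|\mathrm N_{F/\Q}(\alpha)| > 1$, the inequality of arithmetic and geometric means shows that $\min(T_j) \to \infty$. For $j \geq s$, the lattice $(N, T_j)$ is represented by $M$ at $\qq$ through $g \phi_j$, and at every other prime through $\phi_j$. If $x$ were a global representation, then $y = x \phi_j^{-1}$ would satisfy $y(v_0) \in \Sigma \cap M_\qq$, which is impossible.
\end{proof}

\begin{thebibliography}{ELMW}

\bibitem[Bor]{Bor} M. Borovoi, \emph{Abelianization of the second nonabelian Galois cohomology}, Duke Math. J. 72 (1993), 217--239.

\bibitem[ELMW]{ELMW} M. Einsiedler, E. Lindenstrauss, A. Mohammadi and A. Wieser, \emph{Effective equidistribution of semisimple adelic periods and representations of quadratic forms}, arXiv:2503.21068.

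\bibitem[EV]{EV} J. Ellenberg and A. Venkatesh, \emph{Local-global principles for representations of quadratic forms}, Invent. Math. 171 (2008), 257--279.

\bibitem[HKK]{HKK} J. S. Hsia, Y. Kitaoka and M. Kneser, \emph{Representations of positive definite quadratic forms}, J. Reine Angew. Math. 301 (1978), 132--141.

\bibitem[HP]{HP} J. S. Hsia and J. P. Prieto-Cox, \emph{Representations of positive definite Hermitian forms with approximation and primitive properties}, J. Number Theory 47 (1994), 175--189.

\bibitem[Jac]{Jac} R. Jacobowitz, \emph{Hermitian forms over local fields}, Amer. J. Math. 84 (1962), 441--465.

\bibitem[Kat]{Katz} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton University Press, 1990.

\bibitem[Ki1]{Ki1} Y. Kitaoka, \emph{Modular forms of degree $n$ and representation by quadratic forms II}, Nagoya Math. J. 87 (1982), 127--146.

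\bibitem[Ki2]{Ki2} Y. Kitaoka, \emph{Some remarks on representations of positive definite quadratic forms}, Nagoya Math. J. 115 (1989), 23--41.

\bibitem[Ki3]{Ki3} Y. Kitaoka, \emph{The minimum and the primitive representation of positive definite quadratic forms}, Nagoya Math. J. 133 (1994), 127--153; part II, ibid. 141 (1996), 1--27.

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998), 339--360.

\bibitem[KT]{KT} D. Kleinbock and G. Tomanov, \emph{Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation}, Comment. Math. Helv. 82 (2007), 519--581.

\bibitem[Knu]{Knus} M.-A. Knus, \emph{Quadratic and Hermitian forms over rings}, Springer, 1991.

\bibitem[Mum]{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1973.

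\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Sch]{Sch} W. Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.

\bibitem[SP]{SP} R. Schulze-Pillot, \emph{Local conditions for global representations of quadratic forms}, Acta Arith. 138 (2009), 289--299.

\bibitem[Shi]{Shi} G. Shimura, \emph{Arithmetic of alternating forms and quaternion hermitian forms}, J. Math. Soc. Japan 15 (1963), 33--65; \emph{Arithmetic of unitary groups}, Ann. of Math. 79 (1964), 369--409.

\end{thebibliography}

\end{document}
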